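\documentclass[12pt,reqno]{amsart}

\usepackage{times}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
{\theoremstyle{remark}\newtheorem*{remark}{Remark}}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Pol}{\mathcal O}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Almost everywhere divergence of Fourier series on non-amenable groups and quantum groups}
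\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that Carleson's theorem fails for Fourier series summed by word
  length on every finitely generated non-amenable group, and more generally on
  every finitely generated non-amenable unimodular discrete quantum group. This
  covers free groups and the duals of $O_N^+$, $N\geq 3$. The failure is as
  strong as possible: for a generic element $x$ of the reduced $C^*$-algebra,
  the partial sums satisfy $\sup_n\|fS_n(x)f\|=\infty$ for every non-zero
  projection $f$ of the von Neumann algebra.
\end{abstract}

\maketitle

\section{Introduction}

The theorem of Carleson and Hunt \cite{Ca66,Hu68}, which settled Lusin's
problem, says that the Fourier series of a function in $L_p(\mathbb T)$, $p>1$,
converges almost everywhere. The problem still makes sense when $\Z$ is replaced
by a finitely generated group $\Gamma$. An element $x$ of the group von Neumann
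algebra has a Fourier series $\sum_g x(g)\lambda(g)$, and the word length
provides partial sums
\[
S_n(x)=\sum_{|g|\le n}x(g)\lambda(g).
\]
Egorov's theorem suggests the substitute for convergence almost everywhere,
namely almost uniform convergence or its weaker bilateral version (see
Section~\ref{sub_fourier}). The same definitions apply to compact matrix quantum
groups such as the free orthogonal quantum groups $O_N^+$.

Convergence in norm is closely tied to Property RD. Haagerup's inequality
\cite{Ha79} and its quantum version \cite{Ve07} give uniform convergence for
sufficiently smooth elements, see \cite{BeCo09}, and $L_p$-versions of these
inequalities were obtained in \cite{RiXu16} for free groups and in \cite{BVY21}
for $O_N^+$. Bo\.zejko and Fendler showed that norm convergence fails in the
$L_p$-spaces of free groups when $p<3/2$ or $p>3$ \cite{BoFe06}. For smoother
summation methods we refer to \cite{MeSa17}, and for recent work on truncations
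to balls to \cite{GPPW26,Ar26,GLPPWZ26}. In $L_2$, of course, the partial sums
always converge in norm.

\bigskip

Less is known about pointwise convergence. The Menshov--Rademacher theorem of
Defant and Junge \cite{DeJu04} applies to general orthogonal series, and gives
convergence of $S_n(x)$ when the homogeneous components of $x$ satisfy
$\sum_k(\log k)^2\|p_kx\|_2^2<\infty$. Fej\'er and Bochner--Riesz means on
quantum tori were treated in \cite{ChXuYi13}. The most general results are those
of Hong, Wang and Wang \cite{HWW24}, which cover Fej\'er type means on amenable
groups and quantum groups, as well as smooth radial multipliers and
Bochner--Riesz means on free groups and other hyperbolic groups. Mei and
Vargas-Loaiza recently obtained norm convergence on free groups along
subsequences after rearrangement \cite{MeVa26}. None of these results reaches
the full sequence $(S_n(x))_n$ for an arbitrary $x\in L_2$. To our knowledge,
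Lusin's problem was open for every non-amenable group, even for $\Gamma=\F_2$
and $x\in C^*_r(\F_2)$.

\bigskip

In this article we solve the problem, in the negative, for all of these groups.
Let $\G$ be a compact matrix quantum group of Kac type which is not coamenable,
for instance the dual of a finitely generated non-amenable group, with any
finite generating set. We prove that the elements $x\in C_r(\G)$ such that
\begin{equation}\label{eq_main}
  \sup_n\|fS_n(x)f\|=\infty
  \quad\text{for every non-zero projection } f\in L_\infty(\G)
\end{equation}
contain a dense $G_\delta$ set (Theorem~\ref{thm_main}). In the commutative
case \eqref{eq_main} would mean that $\sup_n|S_n(x)|=\infty$ almost everywhere.
Thus the behaviour that Kolmogorov found for integrable functions on the circle
occurs here for generic ``continuous functions''. In particular there is neither
bilateral almost uniform convergence nor a maximal inequality on any $L_p$
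(Corollary~\ref{cor_main}).

Our argument resembles the mechanism behind the Khintchine inequality of Brannan,
Vergnioux and Youn \cite{BVY21}. There a product is split according to the
number of cancelled letters. The pieces are orthogonal, so they add up in
$\ell_2$ rather than in $\ell_1$, and this makes the $L_4$-norm much smaller
than the operator norm. For our counterexample,
Property RD is not assumed. We construct a
matrix indexed by a tree as a sum of $D$ pieces with different cancellation
depths, each carrying a copy of Menshov's example \cite{Me23} in one variable.
One copy only gives a one-sided lower bound, which is destroyed by removing a
projection of small trace. Orthogonality between the $D$ depths, together with an
$L_4$-estimate, turns this into a two-sided bound which survives the removal
(Proposition~\ref{prop_matrix}). We then show that truncations of such matrices
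are reproduced by the maps $S_n$ inside arbitrarily small corners of
$L_\infty(\G)$ (Proposition~\ref{prop_embed}). This rests on the existence of
unitaries of prescribed length in these corners
(Proposition~\ref{prop_unitary}).

Several ingredients are borrowed. The link between Menshov's example and
triangular truncation goes back to \cite{KwPe70}. The logarithmic growth of
matricial one-sided maximal functions appears in \cite{NPTV02}, and Hong and
Ricard showed that almost uniform convergence can fail for martingales in $L_p$,
$p<2$ \cite{HoRi24}. Conjugation by diagonal unitaries is the usual way to relate
Schur and Fourier multipliers, see \cite{NeRi11}. Our unitaries are a
discretization of a unitary Brownian motion, compare \cite{Bi97}.

Section~\ref{sec_prelim} fixes the notation and collects facts about the random
walk on $\Irr(\G)$. Section~\ref{sec_matrix} contains the matrix construction
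and Section~\ref{sec_embed} the transference to $L_\infty(\G)$. The divergence
theorem is deduced in Section~\ref{sec_div}.

\section{Preliminaries}\label{sec_prelim}

We refer to \cite{Wo98,NeTu13} for compact quantum groups. A reader interested
only in discrete groups can take $C_r(\G)=C^*_r(\Gamma)$ throughout. Inner
products are linear in the second variable, and $\tr$ is the normalized trace of
a matrix algebra.

\subsection{Compact quantum groups}

Let $\G$ be a compact matrix quantum group of Kac type. We denote by
$\Pol(\G)\subset C_r(\G)\subset M=L_\infty(\G)$ its Hopf $*$-algebra, its reduced
$C^*$-algebra and its von Neumann algebra. The Haar state $\tau$ is a trace, and
$M$ acts by left multiplication on $L_2=L_2(M,\tau)$, with cyclic vector $\xi_0$.
For $\alpha\in\Irr(\G)$ of dimension $d_\alpha$, the coefficients
$u^\alpha_{ij}$ are orthogonal and $\|u^\alpha_{ij}\|_2^2=1/d_\alpha$.

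We fix a finite generating subset of $\Irr(\G)$ which is stable under conjugation
and contains the trivial representation. Let $u=(u_{ij})$ be the direct sum of
its elements, $\nu=\dim u$ and $\chi=\sum_iu_{ii}$. The \emph{length} $|\alpha|$
is the least $k$ such that $\alpha\subset u^{\otimes k}$. In the group case
$\Irr(\G)=\Gamma$, the matrix $u$ is diagonal with entries $\lambda(s)$, where
$s$ runs over a symmetric generating set containing the unit, and $|\cdot|$ is
the word length.

By Kesten's criterion \cite[Theorem~6.1]{Ba99}, $\G$ fails to be coamenable if
and only if
\begin{equation}\label{eq_kesten}
  \|\chi\|_{C_r(\G)}<\nu .
\end{equation}
For duals of groups this is the non-amenability of $\Gamma$. It holds for $O_N^+$
when $N\geq3$.

Let $E_Z$ be the center-valued trace of $M$. We call a non-zero projection $e$
\emph{uniform} if $E_Z(e)=cz$ for a scalar $c\in(0,1]$ and a central projection
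$z$. If $M$ is of type $\mathrm{II}_1$, every non-zero projection dominates a
uniform one. Moreover a uniform projection is, for each $d$, a sum of $d$
equivalent projections, and these are again uniform.

\subsection{Fourier series}\label{sub_fourier}

Let $p_k$ be the orthogonal projection of $L_2$ onto the span of the coefficients
of the irreducible representations of length $k$. For $I\subset\R$ we put
$p_I=\sum_{k\in I}p_k$, and the \emph{partial sums} are
\[
S_r=p_{[0,r]}\qquad(r\geq0).
\]
Each $S_r$ has finite rank and takes values in $\Pol(\G)$, so it is bounded on
$C_r(\G)$.

A sequence $(x_n)$ in $M$ converges to $x$ \emph{bilaterally almost uniformly}
if for each $\eps>0$ there is a projection $f\in M$ with $\tau(1-f)<\eps$ and
$\|f(x_n-x)f\|\to0$. Almost uniform convergence is the stronger requirement
$\|(x_n-x)f\|\to0$.

\subsection{The random walk}

Consider the unital completely positive map
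\[
\Phi(T)=\frac1\nu\sum_{i,j}u_{ij}^*Tu_{ij}\qquad(T\in B(L_2)).
\]
Its power $\Phi^l$ is given by the same formula with $u^{\otimes l}$ and $\nu^l$
in place of $u$ and $\nu$. The representation $(u_{ij}^*)$ is unitarily
equivalent to $u$, so that $\Phi(T)=\nu^{-1}\sum u_{ij}Tu_{ij}^*$ as well, and
likewise for $\Phi^l$. Taking real and imaginary parts of coefficients, we obtain
for each $l$ a finite family of self-adjoint elements $b^{(l)}_a\in\Pol(\G)$ with
\begin{equation}\label{eq_kraus}
  \Phi^l(T)=\sum_a b^{(l)}_a\,T\,b^{(l)}_a,\qquad \sum_a (b^{(l)}_a)^2=1 .
\end{equation}

\begin{lemma}\label{lem_mix}
  For all $y\in M$ we have $\|\Phi^l(y)-E_Z(y)\|_2\to0$ as $l\to\infty$.
\end{lemma}

\begin{proof}
  By \eqref{eq_kraus}, the restriction of $\Phi$ to $M$ extends to a self-adjoint
  contraction of $L_2$. Since $u$ contains the trivial representation, its
  spectrum lies in $[2/\nu-1,1]$. Hence $\Phi^l$ converges strongly to the
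  projection onto the fixed vectors. The identity
  $\sum_a\|b^{(1)}_a\zeta-\zeta b^{(1)}_a\|_2^2=2\langle\zeta,\zeta-\Phi\zeta\rangle$
  shows that these are exactly the central vectors.
\end{proof}

Define probability measures on $\N_0$ by
$\mu_n(I)=\langle\xi_0,\Phi^n(p_I)\xi_0\rangle$. If $m_n(\alpha)$ denotes the
multiplicity of $\alpha$ in $u^{\otimes n}$, the orthogonality relations give
\begin{equation}\label{eq_mu}
  \mu_n(I)=\nu^{-n}\sum_{|\alpha|\in I}m_n(\alpha)\,d_\alpha .
\end{equation}
In the group case $\mu_n$ is the law of the length of the lazy simple random walk
at time $n$, and the next two lemmas are classical.

\begin{lemma}\label{lem_speed}
  There is $\gamma\in[0,1]$ such that
  $\mu_n(\{k:|k-\gamma n|\geq\theta n\})\to0$ for every $\theta>0$.
\end{lemma}

\begin{proof}
  Let $X_n$ be the operator on $(\C^\nu)^{\otimes n}$ which equals $|\alpha|$ on
  the $\alpha$-isotypic component of $u^{\otimes n}$. By \eqref{eq_mu} its law
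  with respect to $\tr$ is $\mu_n$. It is central in the algebra of
  self-intertwiners, so $X_{m+n}$, $X_m\otimes1$ and $1\otimes X_n$ commute.
  Subadditivity of the length gives $X_{m+n}\le X_m\otimes1+1\otimes X_n$. Hence
  $\tr(X_n)/n$ converges to some $\gamma\in[0,1]$.

  For fixed $m$, the same argument dominates $X_n$ by $m$ plus a sum of
  $\lfloor n/m\rfloor$ independent copies of $X_m$, all commuting with $X_n$. We
  apply the weak law of large numbers and then let $m\to\infty$. Since
  $0\le X_n/n\le1$, this gives $\tr((X_n/n-\gamma)_+)\to0$. As
  $\tr(X_n/n-\gamma)\to0$, we conclude that $\tr|X_n/n-\gamma|\to0$.
\end{proof}

We call $\gamma$ the \emph{speed}. The only properties of $\G$ needed later are
the following.

\begin{lemma}\label{lem_nonamen}
  If $\G$ is not coamenable, then
  \begin{equation}\label{hyp}\tag{H}
    \gamma>0\quad\text{and}\quad M\text{ is of type }\mathrm{II}_1 .
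  \end{equation}
\end{lemma}

\begin{proof}
  We have $\sum_\alpha m_n(\alpha)^2=\|\chi^n\|_2^2\le\|\chi\|^{2n}$ and
  $\sum_{|\alpha|\le k}d_\alpha\le\nu^k$. By \eqref{eq_mu} and the
  Cauchy--Schwarz inequality,
  $\mu_n([0,\theta n])\le(\|\chi\|/\nu)^n\nu^{\theta n}$. By \eqref{eq_kesten}
  this tends to $0$ for small $\theta>0$, so $\gamma>0$.

  If $M$ had a type I summand, there would be a unital $*$-homomorphism
  $\pi:C_r(\G)\to M_n(\C)$. In the Kac case the antipode $\kappa$ is a
  $*$-antiautomorphism of $C_r(\G)$, so $\pi'(x)=\pi(\kappa(x))^t$ is a
  representation too. Compose $(\pi\otimes\pi')\Delta$ with the vector state
  $a\otimes b^t\mapsto\tr(ab)$. This gives a state $\varphi$ on $C_r(\G)$ with
  $\varphi(u_{ij})=\sum_k\tr\pi(u_{ik}u_{jk}^*)=\delta_{ij}$. Then
  $\varphi(\chi)=\nu$, contradicting \eqref{eq_kesten}.
\end{proof}

\section{On truncations of matrices indexed by a tree}\label{sec_matrix}

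The vertices of the rooted binary tree are the finite words in the letters
$\mathtt0$ and $\mathtt1$. The distance $\dist(a,b)$ is the total number of
letters left in $a$ and $b$ after cancelling their longest common prefix. A
\emph{labelled matrix} is a matrix $A\in M_d(\C)$ together with vertices
$a_1,\dots,a_d$ and $b_1,\dots,b_d$, not necessarily distinct, attached to its
rows and to its columns. Its truncations are
\[
A^{[n]}_{ij}=\begin{cases}A_{ij}&\text{if }\dist(a_i,b_j)\le n,\\
  0&\text{otherwise.}\end{cases}
\]

We begin with a form of Menshov's example. Let $(\delta_k)_{1\le k\le D}$ be the
canonical basis of $H=\C^D$, and put $\psi_s=\delta_1+\dots+\delta_s$.

\begin{lemma}\label{lem_menshov}
  There is an orthonormal basis $(v_s)_{1\le s\le D}$ of $H$ such that the numbers
  $\alpha_s=\langle\psi_s,v_s\rangle$ are positive and
  \[
  \frac1D\sum_{s=1}^D\alpha_s\geq\frac{\log D}{2\pi},\qquad
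  \|v_s\|_{\ell_1}\le2+\log D .
  \]
\end{lemma}

\begin{proof}
  Put $v_s(k)=\big(D\sin(\pi(s-k+\frac12)/D)\big)^{-1}$. Summing a geometric
  series, we get
  \[
  i\,v_s(k)=\frac1D\sum_{m=0}^{D-1}
  e^{2\pi i(m+\frac12)(s+\frac12)/D}\,e^{-2\pi i(m+\frac12)k/D}.
  \]
  So the matrix $(i\,v_s(k))$ is a product of two unitary matrices. Next,
  \[
  \alpha_s=\sum_{r=0}^{s-1}\frac1{D\sin(\pi(r+\frac12)/D)}
  \geq\frac1\pi\sum_{r=0}^{s-1}\frac1{r+\frac12}\geq\frac{\log(2s+1)}\pi,
  \]
  which is at least $(\log D)/\pi$ for $s\geq D/2$. Finally
  $\|v_s\|_{\ell_1}=\alpha_D$ by periodicity. The inequality $\sin\pi y\geq2y$ on
  $[0,\frac12]$ bounds this by
  $\sum_{0\le r\le(D-1)/2}(r+\frac12)^{-1}\le2+\log D$.
\end{proof}

The next statement is the heart of the article. Conditions (1) and (3) say that
the truncations are large along an entire basis, the level of truncation
depending on the basis vector. Condition (2) says that they are nowhere much
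larger.

\begin{proposition}\label{prop_matrix}
  Let $D$ be large enough and $d=D^D$. There exist a labelled matrix
  $A\in M_d(\C)$ with $\|A\|\le1$, and integers $n_\sigma$ and unit vectors
  $\xi_\sigma,\eta_\sigma\in\C^d$ indexed by a set of cardinality $d$, such that:
  \begin{enumerate}
  \item $(\eta_\sigma)$ is an orthonormal basis, and
    $\tr\big[(\sum_\sigma\xi_\sigma\xi_\sigma^*)^2\big]\le2$;
  \item $\|A^{[n_\sigma]}\|\le5\log D$ for all $\sigma$;
  \item $\displaystyle\frac1d\sum_\sigma
    \langle\xi_\sigma,A^{[n_\sigma]}\eta_\sigma\rangle\geq\frac{\log D}{4\pi}$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  \emph{The matrix.} Let $\Pi=\psi_D\psi_D^*/D$, a rank one projection on $H$.
  The spaces $\mathcal H=H^{\otimes D}$ and
  $\mathcal K=\bigoplus_{j=1}^DH^{\otimes(D-1)}$ both have dimension $d$. We
  define $A:\mathcal H\to\mathcal K$ by its components
  \[
  A_j=(1-\Pi)^{\otimes(j-1)}\otimes D^{-1/2}\psi_D^*\otimes1^{\otimes(D-j)}
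  \qquad(1\le j\le D).
  \]
  Then $A^*A=\sum_jA_j^*A_j=1-(1-\Pi)^{\otimes D}$, so $\|A\|\le1$.

  We view $A$ as a matrix using the basis
  $\delta_{k_1}\otimes\dots\otimes\delta_{k_D}$ of $\mathcal H$ and, in the
  $j$-th summand of $\mathcal K$, the basis
  \[
  v_{s_1}\otimes\dots\otimes v_{s_{j-1}}\otimes
  \delta_{k_{j+1}}\otimes\dots\otimes\delta_{k_D}.
  \]
  Columns are thus indexed by $(k_1,\dots,k_D)$ and rows by
  $(j;s_1,\dots,s_{j-1};k_{j+1},\dots,k_D)$. An entry vanishes unless its row and
  its column have the same $k_{j+1},\dots,k_D$.

  \emph{The labels.} Put $\Lambda_j=(D+1)^{D-j}$ and $\Lambda=D\sum_j\Lambda_j$.
  For $0\le k\le D$ consider the word
  $c_j(k)=\mathtt0^{(D-k)\Lambda_j}\mathtt1^{k\Lambda_j}$, of length
  $D\Lambda_j$. We label the column $(k_1,\dots,k_D)$ by
  $c_D(k_D)\cdots c_1(k_1)$, and the row
  $(j;s_1,\dots,s_{j-1};k_{j+1},\dots,k_D)$ by
  \[
  c_D(k_D)\cdots c_{j+1}(k_{j+1})\,c_j(0)\,\mathtt0^m,\qquad
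  m=D\sum_{i\geq j}\Lambda_i+2\sum_{i<j}\Lambda_is_i .
  \]
  For a non-zero entry, the longest common prefix of the two labels is
  $c_D(k_D)\cdots c_{j+1}(k_{j+1})\mathtt0^{(D-k_j)\Lambda_j}$. After cancelling
  it, $k_j\Lambda_j+m$ letters remain in the row label and
  $k_j\Lambda_j+D\sum_{i<j}\Lambda_i$ in the column label. The distance is
  therefore
  \begin{equation}\label{eq_dist}
    \Lambda+2\Big(\sum_{i<j}\Lambda_is_i+\Lambda_jk_j\Big).
  \end{equation}
  Note that it does not depend on $k_1,\dots,k_{j-1}$.

  \emph{The truncations.} For $\sigma\in\{1,\dots,D\}^D$ put
  $n_\sigma=\Lambda+2\sum_i\Lambda_i\sigma_i$. Comparing expansions in base
  $D+1$, we see that \eqref{eq_dist} is at most $n_\sigma$ if and only if
  $(s_1,\dots,s_{j-1},k_j)\le(\sigma_1,\dots,\sigma_j)$ in the lexicographic
  order. So a row is kept entirely if
  $(s_1,\dots,s_{j-1})<(\sigma_1,\dots,\sigma_{j-1})$, and erased if the opposite
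  strict inequality holds. In the case of equality, the entries with
  $k_j\le\sigma_j$ are kept. Writing $w_s=(1-\Pi)v_s$, we obtain
  \[
  A^{[n_\sigma]}=P^\sigma A+B^\sigma,\qquad
  B^\sigma_j=v_{\sigma_1}w_{\sigma_1}^*\otimes\dots\otimes
  v_{\sigma_{j-1}}w_{\sigma_{j-1}}^*\otimes D^{-1/2}\psi_{\sigma_j}^*
  \otimes1^{\otimes(D-j)},
  \]
  where $P^\sigma$ is the projection onto the rows of the first kind.

  \emph{Proof of (1).} We take
  \[
  \eta_\sigma=\bigotimes_{i=1}^Dv_{\sigma_i}\in\mathcal H,\qquad
  \xi_\sigma=D^{-1/2}\bigoplus_{j=1}^D\ \bigotimes_{i\neq j}v_{\sigma_i}\in\mathcal K .
  \]
  Let $\Xi=\sum_\sigma\xi_\sigma\eta_\sigma^*$, so that
  $\sum_\sigma\xi_\sigma\xi_\sigma^*=\Xi\Xi^*$. The $j$-th component of $\Xi$ is
  $1^{\otimes(j-1)}\otimes\omega^*\otimes1^{\otimes(D-j)}$, where $\omega$ is the
  unit vector $D^{-1/2}\sum_sv_s$. Hence $\Xi^*\Xi$ is a sum of $D$ independent
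  projections of trace $1/D$, and
  $\tr[(\Xi\Xi^*)^2]=\tr[(\Xi^*\Xi)^2]=1+(1-1/D)\le2$.

  \emph{Proof of (2).} Put $\lambda=2+\log D$. By Lemma~\ref{lem_menshov} we have
  $\|\Pi v_s\|^2\le\lambda^2/D$, so $\frac12\le\|w_s\|\le1$ for large $D$. Also
  $|\langle\psi_s,w_s\rangle|\le\|w_s\|_{\ell_1}\le2\lambda$. Let $e_s$ be the
  projection onto $\C w_s$. Then $\|e_s\psi_s\|\le4\lambda$, while
  $\|(1-e_s)\psi_s\|\le\sqrt D$.

  Split $B^\sigma=B'+B''$ by writing
  $\psi_{\sigma_j}=e_{\sigma_j}\psi_{\sigma_j}+(1-e_{\sigma_j})\psi_{\sigma_j}$ in
  the $j$-th component. We have $\|B'_j\|\le4\lambda/\sqrt D$, and therefore
  $\|B'\|\le4\lambda$. We also have $\|B''_j\|\le1$ and $B''_j=B''_jQ_j$, where
  \[
  Q_j=e_{\sigma_1}\otimes\dots\otimes e_{\sigma_{j-1}}\otimes(1-e_{\sigma_j})
  \otimes1^{\otimes(D-j)}.
  \]
  These projections are mutually orthogonal, so $\|B''\|\le1$. Altogether
  $\|A^{[n_\sigma]}\|\le4\lambda+2$, which is at most $5\log D$ for large $D$.

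  \emph{Proof of (3).} Since $P^\sigma\xi_\sigma=0$, we have
  \[
  \langle\xi_\sigma,A^{[n_\sigma]}\eta_\sigma\rangle
  =\langle\xi_\sigma,B^\sigma\eta_\sigma\rangle
  =\frac1D\sum_{j=1}^D\alpha_{\sigma_j}\prod_{i<j}\|w_{\sigma_i}\|^2 .
  \]
  The average of $\|w_s\|^2$ over $s$ is $\tr(1-\Pi)=1-1/D$. The average over
  $\sigma$ of the expression above is thus
  \[
  \big(1-(1-1/D)^D\big)\,\frac1D\sum_s\alpha_s\geq\frac12\cdot\frac{\log D}{2\pi}.
  \qedhere
  \]
\end{proof}

\section{Transference to the corners of $L_\infty(\G)$}\label{sec_embed}

In this section we assume \eqref{hyp}. All random variables take finitely many
values.

\subsection{Random elements of given length}

For $l\in\N$ let $G^{(l)}=\sum_a\epsilon_ab^{(l)}_a$, where the $\epsilon_a$ are
independent uniform signs. This is a random self-adjoint element of $M$, with the
same law as $-G^{(l)}$. By \eqref{eq_kraus},
\begin{equation}\label{eq_cov}
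  \E\big[G^{(l)}\,T\,G^{(l)}\big]=\Phi^l(T)\qquad(T\in B(L_2)).
\end{equation}
We write $G_1,G_2,\dots$ for independent copies of $G^{(l)}$, leaving $l$
implicit.

\begin{lemma}\label{lem_monomial}
  Let $k\geq0$, $y_0,\dots,y_k\in M$ and $Z=y_0G_1y_1\cdots G_ky_k$.
  \begin{enumerate}
  \item For each $i$ we have
    $(\E\|Z\|_2^2)^{1/2}\le\|y_i\|_2\prod_{j\neq i}\|y_j\|$.
  \item Let $\theta>0$ and $J_l=\{n:|n-k\gamma l|\geq\theta l\}$. Then
    $\E\|p_{J_l}Z\|_2^2\to0$ as $l\to\infty$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  If $X$ is independent of $G_j$, then $\E\|XG_j\|_2^2=\E\|G_jX\|_2^2=\E\|X\|_2^2$,
  because $\E G_j^2=1$. Removing factors from both ends of $Z$ gives (1).

  For (2), Kaplansky's density theorem and (1) reduce the problem to the case
  $y_j\in\Pol(\G)$, the error being uniform in $l$. Since $u$ contains the trivial
  representation, there is $s$ such that all the $y_j$ are linear combinations of
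  coefficients of $u^{\otimes s}$. By the Cauchy--Schwarz inequality there is a
  constant $K$ with $y_j^*Ty_j\le K\Phi^s(T)$ for all $j$ and all $T\geq0$ in
  $B(L_2)$. Using \eqref{eq_cov} we get
  \begin{align*}
    \E\|p_{J_l}Z\|_2^2
    &=\big\langle\xi_0,\,y_k^*\,\Phi^l\big(\cdots y_1^*\,\Phi^l(y_0^*p_{J_l}y_0)\,
    y_1\cdots\big)\,y_k\,\xi_0\big\rangle\\
    &\le K^{k+1}\mu_{kl+(k+1)s}(J_l).
  \end{align*}
  For $k\geq1$ this tends to $0$ by Lemma~\ref{lem_speed}. For $k=0$ it vanishes
  as soon as $\theta l>s$.
\end{proof}

\subsection{Unitaries of prescribed length}

\begin{proposition}\label{prop_unitary}
  Let $q\in M$ be a uniform projection, $F\subset M$ a finite set of contractions,
  $R\in\N$ and $\eta>0$. There exist $L>0$ and a random unitary $W$ of $qMq$, with
  the same law as $W^*$, with the following property. If $W_1,W_2,\dots$ are
  independent copies of $W$, then for all $0\le r\le R$ and $y,y'\in F$,
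  \[
  \E\big\|p_{I(r)}(y\,W_1\cdots W_r\,y')\big\|_2^2\le\eta,
  \qquad\text{where } I(r)=\{n:|n-rL|\geq L/2\}.
  \]
  The empty product is understood to be $q$.
\end{proposition}

\begin{proof}
  Write $E_Z(q)=cz$. The construction depends on three parameters $t,l,m\in\N$,
  which will be chosen large in this order. Put $\eps=\sqrt{t/m}$ and
  $B_j=qG_jq$, and let $U_j=\exp(i\eps B_j)$, computed in $qMq$. We set
  \[
  W=U_1\cdots U_m,\qquad L=c\gamma tl .
  \]
  The law of $W$ is invariant under the adjoint, and $W_1\cdots W_r$ has the law of
  $U_1\cdots U_{rm}$. We have $\E B_j^2=q\Phi^l(q)q\le q$, and
  Lemma~\ref{lem_mix} shows that
  \[
  \rho_l:=\|q\Phi^l(q)q-cq\|_2\longrightarrow0\qquad(l\to\infty).
  \]
  Fix $r\le R$ and $y,y'\in F$.

  \emph{Step 1: linearization.} Let $V_j=\sqrt{1-c\eps^2}\,q+i\eps B_j$, for $m$
  large. We claim that
  \begin{equation}\label{eq_linear}
    \limsup_{m\to\infty}\ \E\|U_1\cdots U_{rm}-V_1\cdots V_{rm}\|_2^2
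    \le rt\,e^{2rt}\rho_l^2 .
  \end{equation}
  In what follows $O(\cdot)$ refers to the operator norm, with constants depending
  only on $l$. We have $U_j-V_j=\frac{\eps^2}2(cq-B_j^2)+O(\eps^3)$ and
  $V_j=q+O(\eps)$. Consequently
  \[
  \E[V_jV_j^*]\le(1+\eps^2)q,\qquad
  \big\|\E[V_j(U_j-V_j)^*]\big\|_2\le\eps^2\big(\rho_l/2+O(\eps)\big).
  \]
  The differences $X_j=U_1\cdots U_j-V_1\cdots V_j$ satisfy $X_0=0$ and
  \[
  X_j=X_{j-1}V_j+U_1\cdots U_{j-1}(U_j-V_j).
  \]
  Expand $a_j=\E\|X_j\|_2^2$ and integrate first with respect to $G_j$. This gives
  \begin{align*}
    a_j&\le(1+\eps^2)a_{j-1}+2\eps^2\,a_{j-1}^{1/2}\big(\rho_l/2+O(\eps)\big)+O(\eps^4)\\
    &\le(1+2\eps^2)a_{j-1}+\eps^2\rho_l^2+O(\eps^3).
  \end{align*}
  Since $rm\eps^2=rt$, iterating proves \eqref{eq_linear}.

  \emph{Step 2: the limit $m\to\infty$.} Expand $V_1\cdots V_{rm}$ into monomials
  $B_{j_1}\cdots B_{j_k}$ with $j_1<\dots<j_k$. Each $G_j$ has a symmetric law, so
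  distinct monomials remain orthogonal in expectation after applying any fixed
  linear map. Hence
  \[
  \E\|p_{I(r)}(yV_1\cdots V_{rm}y')\|_2^2
  =\sum_{k=0}^{rm}\binom{rm}k(1-c\eps^2)^{rm-k}\eps^{2k}\,\omega_k(l),
  \]
  where $\omega_k(l)=\E\|p_{I(r)}(yB_1\cdots B_ky')\|_2^2$. By
  Lemma~\ref{lem_monomial}(1) we have $\omega_k(l)\le1$. The $k$-th weight is at
  most $(rt)^k/k!$. By dominated convergence, the sum tends as $m\to\infty$ to
  \[
  \Omega(l)=e^{-crt}\sum_{k\geq0}\frac{(rt)^k}{k!}\,\omega_k(l).
  \]

  \emph{Step 3: the limit $l\to\infty$.} The map $\Psi(x)=q\Phi^l(qxq)q$ is a
  contraction for the $L_2$-norm, and $\|\Psi(q)-cq\|_2=\rho_l$. Therefore
  \[
  \omega_k(l)\le\E\|B_1\cdots B_k\|_2^2=\tau(\Psi^k(q))\le c^k+k\rho_l .
  \]
  Suppose moreover that $|k-crt|\le ct/4$. Then every $n\in I(r)$ satisfies
  $|n-k\gamma l|\geq c\gamma tl/4$. Since $\gamma>0$,
  Lemma~\ref{lem_monomial}(2) applies and gives $\omega_k(l)\to0$. By dominated
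  convergence and Chebyshev's inequality for the Poisson law of parameter $crt$,
  \[
  \limsup_{l\to\infty}\Omega(l)\le
  e^{-crt}\sum_{|k-crt|>ct/4}\frac{(crt)^k}{k!}\le\frac{16r}{ct}.
  \]

  There are finitely many triples $(r,y,y')$. Choose $t$ with $16R/(ct)<\eta/4$.
  Then choose $l$ such that $\Omega(l)<\eta/4$ and $Rt\,e^{2Rt}\rho_l^2<\eta/4$
  for all triples. For $m$ large, Steps 1 and 2 give the result.
\end{proof}

\subsection{Embedding of labelled matrices}

\begin{proposition}\label{prop_embed}
  Let $e\in M$ be a uniform projection, $A\in M_d(\C)$ a labelled matrix with
  $\|A\|\le1$, and $\eta>0$. There exist a unital $*$-homomorphism
  $\pi:M_d(\C)\to eMe$, unitaries $U,V\in eMe$ and $L>0$ such that the map
  $\iota(a)=U\pi(a)V^*$ satisfies
  \[
  \big\|S_{(n+\frac12)L}(\iota(A))-\iota(A^{[n]})\big\|_2\le\eta
  \qquad\text{for all } n\in\N_0 .
  \]
\end{proposition}

\begin{proof}
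  Choose matrix units $(e_{ij})_{i,j\le d}$ in $eMe$ with $\sum_ie_{ii}=e$, and let
  $\pi$ be the associated homomorphism. The projection $q=e_{11}$ is uniform. Put
  $r_{ij}=\dist(a_i,b_j)$, where $a_i$ and $b_j$ are the labels of $A$. We apply
  Proposition~\ref{prop_unitary} with $F=\{e_{ij}\}$, with $R\geq\max r_{ij}$ and
  with tolerance $\eta^2/d^3$. This provides $L$ and $W$.

  Attach an independent copy $W_a$ of $W$ to each non-empty prefix $a$ of a label.
  Define unitaries of $qMq$ by $\beta(\emptyset)=q$ and $\beta(a)=W_a\beta(a')$,
  where $a'$ is $a$ without its last letter. In $\beta(a_i)\beta(b_j)^*$ the
  factors coming from the common prefix cancel. What remains is a product of
  $r_{ij}$ independent factors, each with the law of $W$. So the elements
  $x_{ij}=e_{i1}\beta(a_i)\beta(b_j)^*e_{1j}$ satisfy
  \[
  \sum_{i,j}\|p_{I(r_{ij})}x_{ij}\|_2^2\le\eta^2/d
  \]
  in expectation, hence for some realization, which we fix. Put
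  \[
  U=\sum_ie_{i1}\beta(a_i)e_{1i},\qquad V=\sum_je_{j1}\beta(b_j)e_{1j}.
  \]
  These are unitaries of $eMe$, and $\iota(a)=\sum_{i,j}a_{ij}x_{ij}$ for all
  $a\in M_d(\C)$.

  If $r_{ij}\le n$, every integer larger than $(n+\frac12)L$ belongs to
  $I(r_{ij})$. If $r_{ij}>n$, every integer not larger than $(n+\frac12)L$ does. In
  both cases
  \[
  \big\|S_{(n+\frac12)L}(x_{ij})-1_{\{r_{ij}\le n\}}\,x_{ij}\big\|_2
  \le\|p_{I(r_{ij})}x_{ij}\|_2 .
  \]
  We conclude by the Cauchy--Schwarz inequality, since $\sum_{i,j}|A_{ij}|^2\le d$.
\end{proof}

\section{Applications: divergence of Fourier series}\label{sec_div}

\subsection{Large partial sums in a given corner}

We fix once and for all $\eps_0\in(0,1)$ such that
$10\,(2\eps_0)^{1/4}\le1/(8\pi)$. Let us say that a projection $f$ \emph{almost
  contains} a projection $e$ if $\tau(e(1-f))\le\eps_0\,\tau(e)$.

\begin{proposition}\label{prop_corner}
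  Assume \eqref{hyp}. Let $e\in M$ be a uniform projection and $K>0$. There exist
  $x\in\Pol(\G)$ with $\|x\|\le1$ and $n_0\in\N$ such that every projection
  $f\in M$ which almost contains $e$ satisfies
  \[
  \max_{n\le n_0}\|fS_n(x)f\|\geq K .
  \]
\end{proposition}

\begin{proof}
  Take $D$ large, with $(\log D)/(8\pi)\geq K+1$, and let $d$, $A$, $n_\sigma$,
  $\xi_\sigma$, $\eta_\sigma$ be given by Proposition~\ref{prop_matrix}. Let
  $\iota$ and $L$ be given by Proposition~\ref{prop_embed} with
  $\eta=\frac12(\tau(e)/d)^{1/2}$. By Kaplansky's density theorem there is a
  contraction $x\in\Pol(\G)$ with $\|x-\iota(A)\|_2\le\eta$. Put
  \[
  m_\sigma=\lfloor(n_\sigma+\tfrac12)L\rfloor,\qquad
  Y_\sigma=\iota(A^{[n_\sigma]}),\qquad y_\sigma=\iota(\xi_\sigma\eta_\sigma^*).
  \]
  Then $\|S_{m_\sigma}(x)-Y_\sigma\|_2\le2\eta$. Since $\tau\circ\pi=\tau(e)\tr$,
  each $y_\sigma$ is a partial isometry whose supports have trace $\tau(e)/d$.
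  Proposition~\ref{prop_matrix} now reads as follows:
  \begin{gather*}
    \sum_\sigma y_\sigma^*y_\sigma=e,\qquad
    \Big\|\sum_\sigma y_\sigma y_\sigma^*\Big\|_2^2\le2\tau(e),\\
    \|Y_\sigma\|\le5\log D,\qquad
    \sum_\sigma\tau(y_\sigma^*Y_\sigma)\geq\frac{\log D}{4\pi}\,\tau(e).
  \end{gather*}

  Let $f$ almost contain $e$ and write $g=1-f$. Then
  $\|ege\|_2^2\le\tau(ege)\le\eps_0\tau(e)$. We have
  $\|gy_\sigma\|_1\le\|gy_\sigma\|_2\,(\tau(e)/d)^{1/2}$, and
  $\sum_\sigma y_\sigma y_\sigma^*$ lies in $eMe$. Two applications of the
  Cauchy--Schwarz inequality give
  \[
  \sum_\sigma\|gy_\sigma\|_1\le\tau(e)^{1/2}\,
  \tau\Big(ege\sum_\sigma y_\sigma y_\sigma^*\Big)^{1/2}
  \le(2\eps_0)^{1/4}\,\tau(e).
  \]
  The same bound holds for $\sum_\sigma\|y_\sigma g\|_1$, using
  $\sum_\sigma y_\sigma^*y_\sigma=e$. Since
  $Y_\sigma-fY_\sigma f=gY_\sigma+fY_\sigma g$, we deduce
  \[
  \Big|\sum_\sigma\tau\big(y_\sigma^*(Y_\sigma-fY_\sigma f)\big)\Big|
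  \le5\log D\sum_\sigma\big(\|gy_\sigma\|_1+\|y_\sigma g\|_1\big)
  \le\frac{\log D}{8\pi}\,\tau(e).
  \]
  Replacing $fY_\sigma f$ by $fS_{m_\sigma}(x)f$ changes the sum by at most
  $2\eta\sum_\sigma\|y_\sigma\|_2=\tau(e)$. Therefore
  \[
  \Big|\sum_\sigma\tau\big(y_\sigma^*\,fS_{m_\sigma}(x)f\big)\Big|
  \geq\Big(\frac{\log D}{8\pi}-1\Big)\tau(e)\geq K\tau(e).
  \]
  As $\sum_\sigma\|y_\sigma\|_1=\tau(e)$, the left-hand side is at most
  $\tau(e)\max_\sigma\|fS_{m_\sigma}(x)f\|$. We take $n_0=\max_\sigma m_\sigma$.
\end{proof}

\subsection{The divergence theorem}

\begin{theorem}\label{thm_main}
  Let $\G$ be a compact matrix quantum group of Kac type, equipped with any finite
  generating set. Assume that $\G$ is not coamenable, or more generally that
  \eqref{hyp} holds. Then there is a dense $G_\delta$ subset of $C_r(\G)$ whose
  elements $x$ satisfy
  \[
  \sup_n\|fS_n(x)f\|=\infty
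  \]
  for every non-zero projection $f\in L_\infty(\G)$.
\end{theorem}

\begin{proof}
  By Lemma~\ref{lem_nonamen} we may assume \eqref{hyp}. For a uniform projection
  $e$ and $K\in\N$, let $\mathcal U(e,K)$ be the set of $x\in C_r(\G)$ such that,
  for some $n_0$,
  \[
  \inf_f\ \max_{n\le n_0}\|fS_n(x)f\|>K,
  \]
  the infimum being taken over the projections $f$ which almost contain $e$. This
  set is open, because each $S_n$ is bounded on $C_r(\G)$.

  It is also dense. Indeed, let $x_0\in\Pol(\G)$ and $\theta>0$. The number
  $K_0=\sup_n\|S_n(x_0)\|$ is finite. If $x$ is given by
  Proposition~\ref{prop_corner} for the constant $(K+K_0+1)/\theta$, then
  $x_0+\theta x\in\mathcal U(e,K)$.

  Since $L_2$ is separable, the set of uniform projections has a countable subset
  $\mathcal E$ which is dense for the $L_2$-norm. By Baire's theorem, the
  intersection of the sets $\mathcal U(e,K)$, for $e\in\mathcal E$ and $K\in\N$,
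  is a dense $G_\delta$. Let $x$ belong to it, and let $f$ be a non-zero
  projection. Choose a uniform projection $e_0\le f$. For $e\in\mathcal E$ we have
  \[
  \tau(e(1-f))=\|(1-f)(e-e_0)\|_2^2\le\|e-e_0\|_2^2 .
  \]
  So $f$ almost contains $e$ when $e$ is close enough to $e_0$. For such an $e$ we
  get $\sup_n\|fS_n(x)f\|>K$ for every $K$.
\end{proof}

\begin{corollary}\label{cor_main}
  Let $\G$ be the dual of a finitely generated non-amenable group, with any word
  length, or let $\G=O_N^+$ with $N\geq3$. There exists $x\in C_r(\G)$ whose
  Fourier series does not converge bilaterally almost uniformly. Moreover, for no
  $p\in[1,\infty)$ is there a constant $C$ such that each $x\in C_r(\G)$ and
  $\lambda>0$ admit a projection $f$ with
  \[
  \sup_n\|fS_n(x)f\|\le\lambda\qquad\text{and}\qquad
  \tau(1-f)\le C\lambda^{-p}\|x\|_p^p .
  \]
\end{corollary}

\begin{proof}
  Take $x$ as in Theorem~\ref{thm_main}. Bilateral almost uniform convergence would
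  provide a non-zero projection $f$ with $\sup_n\|fS_n(x)f\|<\infty$. So would the
  inequality above, for large $\lambda$.
\end{proof}

\begin{remark}
  Condition \eqref{hyp} also holds for some amenable groups. The lamplighter group
  $(\Z/2\Z)\wr\Z^3$ has infinite conjugacy classes, and its simple random walks have
  a non-trivial Poisson boundary \cite{KaVe83}, hence positive speed. So
  Theorem~\ref{thm_main} applies to it.
\end{remark}

\begin{remark}
  The truncations $A\mapsto A^{[n]}$ to balls of a tree are uniformly bounded on the
  Schatten classes $S_p$, $1<p<\infty$ \cite{GPPW26}. The divergence above is thus
  not caused by a lack of $L_p$-bounds for these matrix truncations. On the other
  hand the branching of the tree is used in an essential way, since it is what makes
  \eqref{eq_dist} independent of $k_1,\dots,k_{j-1}$. Our argument says nothing
  about Carleson's theorem for operator-valued functions on the circle.
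\end{remark}

Theorem~\ref{thm_main} shows that the weight $(\log k)^2$ in the
Menshov--Rademacher theorem cannot be dropped for non-amenable groups. We do not
know the optimal weight. The matrix of Proposition~\ref{prop_matrix} involves
about $D^D$ lengths and gains only a factor $\log D$, and
Proposition~\ref{prop_unitary} is not quantitative. This leaves the following
problem.

\begin{question}
  Let $\G$ be the dual of $\F_2$, or $O_N^+$ with $N\geq3$. For which increasing
  sequences $(w_k)$ does $\sum_kw_k\|p_kx\|_2^2<\infty$ imply that $S_n(x)$
  converges bilaterally almost uniformly?
\end{question}

\end{document}
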